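\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\Set}[2]{\{#1\mid #2\}}
\newcommand{\seq}[2]{\langle #1\mid #2\rangle}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\OGA}{\mathrm{OGA}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\VV}{\mathrm{V}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\spl}{\operatorname{sp}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\crit}{\operatorname{cr}}
\newcommand{\pt}{\operatorname{pt}}
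\newcommand{\lh}{\operatorname{lh}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\eps}{\varepsilon}

\title[Entangled Sets and Open Colorings]{Entangled Sets and the Failure of Open Coloring Axioms in Generalized Baire Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that $\kappa$ is uncountable and $\kappa=\kappa^{<\kappa}$. We prove, with no further hypothesis, that the lexicographic order on ${}^\kappa2$ has an entangled suborder of cardinality $\kappa^+$. This has the following consequences:
(i) the generalizations to ${}^\kappa\kappa$ of the open coloring axioms of Todor\v{c}evi\'c and of Abraham, Rubin and Shelah are inconsistent, which answers a question of Schlicht and Szir\'aki;
(ii) the generalization to $\kappa$ of Baumgartner's isomorphism principle for $\aleph_1$-dense sets of reals is inconsistent;
(iii) the $\kappa^+$-chain condition is not productive for ${<}\kappa$-closed well-met partial orders; and
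(iv) the open graph axiom for the single space ${}^\kappa\kappa$ has the consistency strength of an inaccessible cardinal.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout the paper, $\kappa$ is an uncountable cardinal satisfying $\kappa=\kappa^{<\kappa}$. In particular, $\kappa$ is regular. For a cardinal $\mu$ with $2\leq\mu\leq\kappa$, the space ${}^\kappa\mu$ carries the topology generated by the sets
$$N_s~=~\Set{x\in{}^\kappa\mu}{s\subseteq x},\qquad s\in{}^{<\kappa}\mu.$$
A coloring $c$ of the pairs from a set $X\subseteq{}^\kappa\mu$ is \emph{continuous} if any two distinct points of $X$ have disjoint neighborhoods $U$ and $U'$ in $X$ such that $c$ is constant on the pairs with one point in $U$ and one in $U'$. A graph on $X$ is \emph{open} if its edge relation is open in $X\times X$.

A basic problem about these spaces is to determine how much of the theory of sets of reals can hold in them. L\"ucke and Schlicht \cite{LS15} obtained results in both directions. On the one hand, they showed that the closed set of codes for well-orders of $\kappa$ is not a continuous image of ${}^\kappa\kappa$, because a continuous parametrization would lead to an infinite descending sequence of ordinals. On the other hand, they showed that a generalization of Martin's Axiom affects the definability of sets of cardinality $\kappa^+$ just as Martin's Axiom affects that of sets of $\aleph_1$ reals.

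The strongest structure theory for sets of $\aleph_1$ reals needs more than Martin's Axiom. It rests on the following three statements, each of which is consistent with $\ZFC$ and follows from the Proper Forcing Axiom.
\begin{itemize}
\item Any two $\aleph_1$-dense sets of reals are order-isomorphic (Baumgartner \cite{Bau73}).
\item If $X$ is a set of $\aleph_1$ reals and $c:[X]^2\to2$ is continuous, then $X$ is a countable union of $c$-homogeneous sets (Abraham, Rubin and Shelah \cite{ARS85}).
\item Every open graph on a set of reals is countably chromatic or has an uncountable clique (Todor\v{c}evi\'c \cite{Tod89}).
\end{itemize}

We show that $\ZFC$ refutes the analogue at $\kappa$ of each of these statements. All three failures come from one construction. Like the example from \cite{LS15}, it is based on codes for the ordinals below $\kappa^+$ and on an infinite descent argument. The rest of this section states the results and derives the corollaries.

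\subsection{Entangled sets}

Given distinct $x,y\in{}^\kappa\mu$, let $\xi$ be least with $x(\xi)\neq y(\xi)$ and define the \emph{splitting pair} of $x$ and $y$ by
$$\spl(x,y)~=~(x(\xi),y(\xi)).$$

\begin{definition}
\begin{enumerate}
\item A \emph{block family of width $\theta$ over a set $X$} is a set of $\kappa^+$ many injective sequences in ${}^\theta X$ with pairwise disjoint ranges.
\item A set $X\subseteq{}^\kappa\mu$ of cardinality $\kappa^+$ is \emph{fully entangled} if the following holds for all $0<\theta<\kappa$. Whenever $\calF$ is a block family of width $\theta$ over $X$ and $\seq{(p_i,q_i)}{i<\theta}$ is a sequence of pairs of distinct ordinals below $\mu$, there are distinct $\vec x,\vec y\in\calF$ with $\spl(x_i,y_i)=(p_i,q_i)$ for all $i<\theta$.
\end{enumerate}
\end{definition}

For $\mu=2$, the definition says that every pattern of lexicographic inequalities occurs between two members of $\calF$. With finite widths, this is the notion of an \emph{entangled} linear order, which goes back to Abraham and Shelah \cite{AS81}. Infinite widths were studied by Shelah in \cite{She97b}. Our main result is proved in Sections \ref{section:types}--\ref{section:construction}.

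\begin{theorem}\label{theorem:main}
If $\kappa=\kappa^{<\kappa}$ is uncountable and $\mu$ is a cardinal with $2\leq\mu\leq\kappa$, then ${}^\kappa\mu$ has a fully entangled subset of cardinality $\kappa^+$.
\end{theorem}

For example, the Continuum Hypothesis implies that there is an entangled linear order of cardinality $\aleph_2$, whatever the value of $2^{\aleph_1}$ may be.

We recall the closest earlier results. Entangled sets can be added by Cohen forcing (see \cite{AS81}). Diagonal arguments of Bonnet and Shelah \cite{BS85} and of Todor\v{c}evi\'c \cite{Tod85} give entangled linear orders of cardinality $\operatorname{cof}(2^\kappa)$, and hence of cardinality $\kappa^+$ if $2^\kappa=\kappa^+$. These arguments work equally well at $\omega$, so they cannot refute principles of the above kind. Shelah obtained further entangled orders from pcf theory, notably at successors of singular cardinals (see \cite{She94,She97b}). For Aronszajn lines, the other main class in the structure theory of uncountable linear orders, non-structure theorems above $\aleph_1$ were proved by Inamdar and Rinot \cite{IR24}.

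\begin{remark}
The bound on the width is optimal. If $X\subseteq{}^\kappa\mu$ has cardinality $\kappa^+$, then all but $\kappa$ many points of $X$ have only neighborhoods of cardinality $\kappa^+$ in $X$. We can therefore recursively build a block family of width $\kappa$ whose members satisfy $x_i\restriction i=x_0\restriction i$ for all $i<\kappa$. Any two members $\vec x,\vec y$ then satisfy $\spl(x_i,y_i)=\spl(x_0,y_0)$ for all large $i$.
\end{remark}

\subsection{Open coloring axioms}

For $X\subseteq{}^\kappa\kappa$, let $\OGA_\kappa(X)$ be the following statement: for every open graph on $X$, either $X$ is a union of $\kappa$ many independent sets or there is a clique of cardinality $\kappa^+$. The \emph{open graph axiom} $\OGA_\kappa$ asserts this for all $X\subseteq{}^\kappa\kappa$.

Schlicht and Szir\'aki \cite{SS23} proved that, after an inaccessible cardinal is L\'evy-collapsed to $\kappa^+$, the statement $\OGA_\kappa(X)$ holds for every $X$ that is definable from a $\kappa$-sequence of ordinals, even with a $\kappa$-perfect clique. The consistency of $\OGA_\kappa$ was left as an open problem (see \cite{Szi18,SS23}). The next result solves it negatively for every $\kappa$.

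\begin{corollary}\label{corollary:coloring}
There are a set $X\subseteq{}^\kappa\kappa$ of cardinality $\kappa^+$ and a continuous coloring $c:[X]^2\to\kappa$ that takes every value on $[H]^2$ whenever $H\subseteq X$ has cardinality $\kappa^+$. Consequently:
\begin{enumerate}
\item $\OGA_\kappa$ is false.
\item There is a continuous coloring of $[X]^2$ with two colors such that $X$ is not a union of $\kappa$ many homogeneous sets.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $X\subseteq{}^\kappa\kappa$ be fully entangled and let $c(x,y)$ be the smaller entry of $\spl(x,y)$. This coloring is continuous. Given $H$ and $j<\kappa$, view $H$ as a block family of width $1$ and realize the pair $(j,j+1)$. This gives the value $j$.

The open graph $c^{-1}\{0\}$ therefore has neither a clique nor an independent set of cardinality $\kappa^+$. Since $\kappa^+$ is regular, (i) and (ii) follow.
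\end{proof}

Colorings of $[\kappa^+]^2$ that take all values on all large sets are well known to exist (see \cite{Tod87,She97a}). The new feature of Corollary \ref{corollary:coloring} is continuity on a space of weight at most $\kappa$. On $\omega_1$, such colorings also exist in $\ZFC$ by \cite{Tod87}, but by \cite{ARS85} it is consistent that none of them is continuous on a set of reals.

Dropping the hypothesis $\kappa=\kappa^{<\kappa}$ does not save the axiom. If $\lambda$ is regular and $\lambda^{<\lambda}>\lambda$, then ${}^\lambda\lambda$ has a discrete subset of cardinality $\lambda^+$. Every graph on this subset is open, and $\lambda^+\not\rightarrow(\lambda^+)^2_2$. Thus $\omega$ is the only regular cardinal at which the open graph axiom can hold.

\subsection{Baumgartner's isomorphism principle}

A linear order is \emph{$\kappa$-saturated} if there is a point strictly between any two subsets $A<B$ of cardinality less than $\kappa$, where $A$ and $B$ may be empty. We call a linear order a \emph{$\kappa^+$-dense real type} if it is $\kappa$-saturated, it has a dense subset of cardinality $\kappa$, and all its nonempty open intervals have cardinality $\kappa^+$. With $\omega$ in place of $\kappa$, this describes the $\aleph_1$-dense sets of reals up to isomorphism. Saturation is required in order to exclude trivial differences between the cofinalities of points. The analogue of Baumgartner's principle says that all $\kappa^+$-dense real types are isomorphic. We show that the number of isomorphism classes is in fact always maximal.

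\begin{corollary}\label{corollary:Baumgartner}
\begin{enumerate}
\item There is a set $X\subseteq{}^\kappa2$ of cardinality $\kappa^+$ such that every strictly monotone map from a subset of $X$ into $X$, with respect to the lexicographic order, moves at most $\kappa$ many points.
\item There are $2^{\kappa^+}$ many $\kappa^+$-dense real types, none of which embeds into another.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $X\subseteq{}^\kappa2$ be fully entangled. If an injection $f$ moves $\kappa^+$ many points, then some set of pairs $(x,f(x))$ is a block family of width $2$. Hence $f$ preserves the order of some two points and reverses the order of some two points.

(ii) Since $\kappa=\kappa^{<\kappa}$, there is a $\kappa$-saturated linear order $Q$ of cardinality $\kappa$. Identify $0<1$ with two of its points and order ${}^\kappa Q$ lexicographically.

We first check that, if $A<B$ are subsets of ${}^\kappa Q$ of cardinality less than $\kappa$, then some $s\in{}^{<\kappa}Q$ has all its extensions strictly between $A$ and $B$. The sequences that are initial segments both of an element of $A$ and of an element of $B$ form a chain. Let $u$ be its union, and note that $\lh(u)<\kappa$. Elements of $A$ that do not extend $u$ branch off to the left of $u$, and elements of $B$ that do not extend $u$ branch off to the right. If $a\in A$ and $b\in B$ both extend $u$, then $a(\lh(u))<b(\lh(u))$. The saturation of $Q$ now provides $q$ such that $s=u^\frown\langle q\rangle$ is as required.

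It follows that
$$L_Y~=~\Set{s^\frown y}{s\in{}^{<\kappa}Q,~y\in Y}$$
is a $\kappa^+$-dense real type for every $Y\subseteq X$ of cardinality $\kappa^+$. It contains $Y$ and is a union of $\kappa$ many copies of $Y$. Partition $X$ into sets $X_{\xi,i}$ of cardinality $\kappa^+$, for $\xi<\kappa^+$ and $i<2$, and consider the sets $\bigcup_\xi X_{\xi,h(\xi)}$ for $h:\kappa^+\to2$. If $Y\neq Y'$ are two of them, then $|Y\setminus Y'|=\kappa^+$. An embedding of $L_Y$ into $L_{Y'}$ would send $\kappa^+$ many points of $Y\setminus Y'$ into a single copy of $Y'$, contrary to (i).
\end{proof}

This result does not address the separate problem of whether all $\aleph_2$-dense sets of ordinary reals can be isomorphic.

\subsection{Chain conditions}

A partial order is \emph{well-met} if any two compatible conditions have a greatest lower bound. The forcing axiom used in \cite{LS15} applies to ${<}\kappa$-closed well-met partial orders that are $\kappa$-linked. Shelah \cite{She97a} showed in $\ZFC$ that the $\aleph_2$-chain condition is not productive. The method of Galvin \cite{Gal80} and Todor\v{c}evi\'c \cite{Tod85} now gives such examples among the ${<}\kappa$-closed well-met partial orders.

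\begin{corollary}
There are ${<}\kappa$-closed well-met partial orders $\PPP_j$, for $j<\kappa$, such that each $\PPP_j$ satisfies the $\kappa^+$-chain condition and no product $\PPP_j\times\PPP_l$ with $j\neq l$ does.
\end{corollary}

\begin{proof}
Take $X$ and $c$ from the proof of Corollary \ref{corollary:coloring}. Let $\PPP_j$ consist of the subsets of $X$ of cardinality less than $\kappa$ all of whose pairs have color $j$, ordered by reverse inclusion. It is ${<}\kappa$-closed and well-met. For $j\neq l$, the conditions $(\{x\},\{x\})$ form an antichain in $\PPP_j\times\PPP_l$.

Consider $\kappa^+$ many conditions in $\PPP_j$. We may assume that they form a $\Delta$-system and that their parts outside the root are enumerated by a block family $\calF$ of width $\theta<\kappa$. We may further assume that there are $\sigma<\kappa$ and pairwise distinct $s_i\in{}^\sigma\kappa$ with $s_i\subseteq x_i$ for all $\vec x\in\calF$ and $i<\theta$. Then $c(x_i,y_{i'})=c(x_i,x_{i'})=j$ for all $\vec x,\vec y\in\calF$ and $i\neq i'$. Since $X$ is fully entangled, there are distinct $\vec x,\vec y\in\calF$ with $c(x_i,y_i)=j$ for all $i<\theta$. The corresponding conditions are compatible.
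\end{proof}

\subsection{Closed sets and their injective images}

By the theorem of Schlicht and Szir\'aki quoted above, it is consistent relative to an inaccessible cardinal that no fully entangled set is definable. In Section \ref{section:closed}, we combine our construction with a result of \cite{LS15} to prove the following counterpart.

\begin{theorem}\label{theorem:closed}
Assume that $\kappa^+$ is not inaccessible in $\LL$.
\begin{enumerate}
\item Some fully entangled subset of ${}^\kappa\kappa$ is a continuous injective image of a closed subset of ${}^\kappa\kappa$.
\item The set $X$ in Corollary \ref{corollary:coloring} can be taken to be closed.
\item $\OGA_\kappa({}^\kappa\kappa)$ fails.
\end{enumerate}
\end{theorem}

In the classical case, the open graph axiom for analytic sets is a theorem of $\ZFC$ (see \cite{Fen93}). In contrast, Theorem \ref{theorem:closed} and the result of \cite{SS23} give the following.

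\begin{corollary}
The existence of an uncountable cardinal $\kappa=\kappa^{<\kappa}$ for which $\OGA_\kappa({}^\kappa\kappa)$ holds is equiconsistent with the existence of an inaccessible cardinal.\qed
\end{corollary}

\subsection{Outline of the construction}

We enumerate each ordinal $\alpha<\kappa^+$ in length $\kappa$ and compare two ordinals by the last stage at which their enumerations look alike. This stage can only decrease when we pass to larger corresponding ordinals. Since $\kappa^\omega=\kappa$, we can compare two infinite increasing sequences of ordinals at once, and the stages must then stabilize. In this way, every block family has two members all of whose coordinates separate at the same stage and at the same \emph{critical point} (Section \ref{section:types}). This is the step that has no analogue at $\omega$. Its conclusion is reminiscent of Todor\v{c}evi\'c's Lipschitz trees (see \cite{Tod07}).

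We have little control over the critical point itself. However, Todor\v{c}evi\'c's method of walks \cite{Tod87} lets us recover from it an ordinal that lies in a set of our choice (Section \ref{section:walks}). We then use that ordinal to select the splitting pairs (Section \ref{section:construction}), much as a point on a walk selects the color in \cite{Tod87}.

\section{Types of ordinals}\label{section:types}

For every $\alpha<\kappa^+$, fix
\begin{itemize}
\item a surjection $e_\alpha:\kappa\to\alpha+1$ with $e_\alpha(0)=\alpha$, and
\item a set $C_\alpha\subseteq\alpha$ of order type at most $\kappa$ with $C_\alpha\setminus\gamma\neq\emptyset$ for all $\gamma<\alpha$.
\end{itemize}
For $\gamma<\alpha$ and $\delta<\kappa$, define
$$\st(\gamma,\alpha)~=~\min(C_\alpha\setminus\gamma)\qquad\text{and}\qquad M(\alpha,\delta)~=~e_\alpha[\delta].$$
Thus $\gamma\leq\st(\gamma,\alpha)<\alpha$. Let $D_\alpha$ be the set of all $0<\delta<\kappa$ such that
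\begin{itemize}
\item[(a)] $M(\gamma,\delta)=M(\alpha,\delta)\cap(\gamma+1)$ for all $\gamma\in M(\alpha,\delta)$, and
\item[(b)] $\st(\gamma,\zeta)\in M(\alpha,\delta)$ for all $\gamma<\zeta$ in $M(\alpha,\delta)$.
\end{itemize}
Both requirements are preserved at limits, and they hold whenever $\delta$ is closed under three suitable binary functions on $\kappa$. Hence $D_\alpha$ is a club in $\kappa$.

\begin{definition}
We write $\alpha\equiv_\delta\beta$ if $\delta\in D_\alpha\cap D_\beta$ and there is an order isomorphism $\pi:M(\alpha,\delta)\to M(\beta,\delta)$ such that
\begin{itemize}
\item $\pi(e_\gamma(i))=e_{\pi(\gamma)}(i)$ for all $\gamma\in M(\alpha,\delta)$ and $i<\delta$, and
\item $\pi(\st(\gamma,\zeta))=\st(\pi(\gamma),\pi(\zeta))$ for all $\gamma<\zeta$ in $M(\alpha,\delta)$.
\end{itemize}
This isomorphism is unique, and we denote it by $\pi^\delta_{\alpha,\beta}$. The relation $\equiv_\delta$ is an equivalence relation on $\Set{\alpha<\kappa^+}{\delta\in D_\alpha}$. Its classes are called \emph{$\delta$-types}. A \emph{type} is a $\delta$-type for some $\delta$.
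\end{definition}

The map $\pi^\delta_{\alpha,\beta}$ sends the largest element $\alpha$ of its domain to $\beta$. Therefore
\begin{equation}\label{equation:pi}
\pi^\delta_{\alpha,\beta}(e_\alpha(i))~=~e_\beta(i)\qquad\text{for all }i<\delta.
\end{equation}
The $\delta$-type of $\alpha$ is determined by the three relations
$$e_\alpha(i)\leq e_\alpha(j),\qquad e_{e_\alpha(i)}(j)=e_\alpha(l),\qquad \st(e_\alpha(i),e_\alpha(j))=e_\alpha(l)$$
in the variables $i,j,l<\delta$. Since $\kappa=\kappa^{<\kappa}$, there are at most $\kappa$ many types.

\begin{lemma}\label{lemma:basic}
Assume that $\alpha\equiv_\delta\beta$, and let $\pi=\pi^\delta_{\alpha,\beta}$.
\begin{enumerate}
\item If $\gamma\in M(\alpha,\delta)$, then $\gamma\equiv_\delta\pi(\gamma)$, and this is witnessed by a restriction of $\pi$.
\item We have $D_\alpha\cap\delta=D_\beta\cap\delta$. If $\eps$ belongs to this set, then $\alpha\equiv_\eps\beta$, and this is witnessed by a restriction of $\pi$.
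\item If $\alpha\neq\beta$, then there is a largest $\eps<\kappa$ with $\alpha\equiv_\eps\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (a), the sets $M(\gamma,\delta)$ and $M(\pi(\gamma),\delta)$ are corresponding initial segments of $M(\alpha,\delta)$ and $M(\beta,\delta)$. They inherit (a) and (b).

(ii) For $\gamma\in M(\alpha,\delta)$ and $\eps<\delta$, we have $\pi[M(\gamma,\eps)]=M(\pi(\gamma),\eps)$. So $\pi$ and its inverse transfer (a) and (b) at $\eps$ between $\alpha$ and $\beta$, and $\pi\restriction M(\alpha,\eps)$ is the required witness.

(iii) Let $\sigma\leq\kappa$ be the supremum of all $\eps$ with $\alpha\equiv_\eps\beta$. By (ii), the union of the witnessing maps is an order isomorphism from $e_\alpha[\sigma]$ onto $e_\beta[\sigma]$. Since $\alpha+1$ and $\beta+1$ are not isomorphic, we have $\sigma<\kappa$. Then $\sigma\in D_\alpha\cap D_\beta$, and the union witnesses $\alpha\equiv_\sigma\beta$.
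\end{proof}

We call $\alpha$ and $\beta$ \emph{similar} if $\alpha\equiv_\delta\beta$ for some $\delta$. If they are similar and distinct, we let $\Delta(\alpha,\beta)<\kappa$ be the largest such $\delta$. We also set $\Delta(\alpha,\alpha)=\kappa$.

\begin{lemma}\label{lemma:monotone}
Assume that $\alpha\equiv_\delta\beta$, and let $\pi=\pi^\delta_{\alpha,\beta}$. If $\gamma\leq\zeta$ are elements of $M(\alpha,\delta)$, then
$$\Delta(\gamma,\pi(\gamma))~\geq~\Delta(\zeta,\pi(\zeta))~\geq~\delta.$$
\end{lemma}

\begin{proof}
The second inequality follows from Lemma \ref{lemma:basic}(i). By (a), there is $i<\delta$ with $\gamma=e_\zeta(i)$, and then $\pi(\gamma)=e_{\pi(\zeta)}(i)$. If $\pi(\zeta)=\zeta$, then $\pi(\gamma)=\gamma$ and we are done. Otherwise, let $\eps=\Delta(\zeta,\pi(\zeta))$. Since $i<\eps$, equation \eqref{equation:pi} shows that $\pi^\eps_{\zeta,\pi(\zeta)}$ sends $\gamma$ to $\pi(\gamma)$. Hence $\gamma\equiv_\eps\pi(\gamma)$ by Lemma \ref{lemma:basic}(i).
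\end{proof}

The following counting argument will be used three times.

\begin{lemma}\label{lemma:thinning}
Let $I$ be a set and $\theta,\sigma<\kappa$. For each $t\in I$, let $a_t<\kappa^+$ and let $\seq{\zeta^t_i}{i<\theta}$ be a sequence of ordinals that are at most $a_t$. Then $I$ is the union of at most $\kappa$ many sets $J$ with the following property: there is $\eps\in[\sigma,\kappa)$ such that, for all $t,t'\in J$ and $i<\theta$,
$$a_t\equiv_\eps a_{t'},\qquad \zeta^t_i\in M(a_t,\eps)\qquad\text{and}\qquad\pi^\eps_{a_t,a_{t'}}(\zeta^t_i)=\zeta^{t'}_i.$$
\end{lemma}

\begin{proof}
For $t\in I$, choose $h_t:\theta\to\kappa$ with $e_{a_t}(h_t(i))=\zeta^t_i$ for all $i<\theta$. Then choose $\eps_t\in D_{a_t}$ above $\sigma$ and above all values of $h_t$. Partition $I$ according to $h_t$, $\eps_t$ and the $\eps_t$-type of $a_t$. There are at most $\kappa$ many pieces, and they are as required by \eqref{equation:pi}.
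\end{proof}

\begin{definition}
Let $\nu\leq a<\kappa^+$ and $\nu'\leq a'<\kappa^+$. The intervals $[\nu,a]$ and $[\nu',a']$ are \emph{synchronized} if $\nu$ and $\nu'$ are distinct and similar and, for $\delta=\Delta(\nu,\nu')$, we have
$$a\equiv_\delta a',\qquad\nu\in M(a,\delta)\qquad\text{and}\qquad\pi^\delta_{a,a'}(\nu)=\nu'.$$
\end{definition}

The next lemma is the key to the construction.

\begin{lemma}\label{lemma:sync}
Let $S\subseteq\kappa^+$ have cardinality $\kappa^+$, and let $a:S\to\kappa^+$ satisfy $a(\nu)\geq\nu$ for all $\nu\in S$. Then there are $\nu,\nu'\in S$ such that $[\nu,a(\nu)]$ and $[\nu',a(\nu')]$ are synchronized.
\end{lemma}

\begin{proof}
For $\xi<\kappa^+$ and $n<\omega$, recursively choose $\nu^\xi_n\in S$ such that $a(\nu^\xi_n)<\nu^\xi_{n+1}$ and such that $b_\xi=\sup_n\nu^\xi_n$ is smaller than $\nu^\eta_0$ whenever $\xi<\eta$. By Lemma \ref{lemma:thinning}, there are $\xi\neq\eta$ and $\eps<\kappa$ such that $b_\xi\equiv_\eps b_\eta$ and, for all $n<\omega$, the map $\pi=\pi^\eps_{b_\xi,b_\eta}$ sends
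$$\nu_n:=\nu^\xi_n~\text{ to }~\nu'_n:=\nu^\eta_n\qquad\text{and}\qquad a_n:=a(\nu^\xi_n)~\text{ to }~a'_n:=a(\nu^\eta_n).$$
Lemma \ref{lemma:monotone} gives
$$\kappa~>~\Delta(\nu_0,\nu'_0)~\geq~\Delta(a_0,a'_0)~\geq~\Delta(\nu_1,\nu'_1)~\geq~\Delta(a_1,a'_1)~\geq~\dots~\geq~\eps.$$
This sequence of ordinals is eventually constant. Pick $n$ and $\delta$ with $\Delta(\nu_n,\nu'_n)=\Delta(a_n,a'_n)=\delta$. Then $a_n\equiv_\delta a'_n$. By Lemma \ref{lemma:basic}, the map $\pi^\delta_{a_n,a'_n}$ extends $\pi^\eps_{a_n,a'_n}=\pi\restriction M(a_n,\eps)$. Since $\nu_n\in M(a_n,\eps)$ by (a), it sends $\nu_n$ to $\nu'_n$. So $[\nu_n,a_n]$ and $[\nu'_n,a'_n]$ are synchronized.
\end{proof}

\begin{definition}
Let $\alpha$ and $\beta$ be distinct and similar, $\delta=\Delta(\alpha,\beta)$ and $\pi=\pi^\delta_{\alpha,\beta}$. The \emph{critical point} $\crit(\alpha,\beta)$ is the least $\gamma\in M(\alpha,\delta)$ with $\Delta(\gamma,\pi(\gamma))=\delta$.
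\end{definition}

The critical point exists, because $\gamma=\alpha$ has the required property. It need not be the least ordinal moved by $\pi$.

\begin{lemma}\label{lemma:critical}
Assume that $[\nu,a]$ and $[\nu',a']$ are synchronized. Let $\delta=\Delta(\nu,\nu')$ and $\pi=\pi^\delta_{a,a'}$.
\begin{enumerate}
\item If $\zeta\in M(a,\delta)$ and $\zeta\geq\nu$, then $[\nu,\zeta]$ and $[\nu',\pi(\zeta)]$ are synchronized, $\Delta(\zeta,\pi(\zeta))=\delta$ and $\crit(\zeta,\pi(\zeta))=\crit(\nu,\nu')$.
\item If $a\equiv_\eps a'$, then $\eps\leq\delta$ and $\pi$ extends $\pi^\eps_{a,a'}$.
\item If $\lambda\in M(a,\delta)$ and $\pi(\lambda)=\lambda$, then $\lambda<\crit(\nu,\nu')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (a) and Lemma \ref{lemma:basic}(i), the maps $\pi^\delta_{\nu,\nu'}$ and $\pi^\delta_{\zeta,\pi(\zeta)}$ are the restrictions of $\pi$ to $M(a,\delta)\cap(\nu+1)$ and $M(a,\delta)\cap(\zeta+1)$. In particular, the two intervals are synchronized. Lemma \ref{lemma:monotone} gives $\delta=\Delta(\nu,\nu')\geq\Delta(\zeta,\pi(\zeta))\geq\delta$. Both critical points are therefore equal to the least $\gamma\in M(a,\delta)$ with $\Delta(\gamma,\pi(\gamma))=\delta$.

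(ii) By (i), we have $\Delta(a,a')=\delta$. Now apply Lemma \ref{lemma:basic}(ii).

(iii) Let $\gamma=\crit(\nu,\nu')$. If $\gamma\leq\lambda$, then Lemma \ref{lemma:monotone} yields $\delta=\Delta(\gamma,\pi(\gamma))\geq\Delta(\lambda,\lambda)=\kappa$, which is false.
\end{proof}

\section{Walks to critical points}\label{section:walks}

Given $\gamma\leq\alpha<\kappa^+$, the \emph{walk from $\alpha$ to $\gamma$} is the finite sequence
$$\alpha~=~\zeta_0~>~\zeta_1~>~\dots~>~\zeta_m~=~\gamma$$
with $\zeta_{l+1}=\st(\gamma,\zeta_l)$ for all $l<m$. As usual, $\rho_2(\gamma,\alpha)$ denotes the number $m$ of its steps. Let $E$ be the stationary set of all ordinals of cofinality $\kappa$ below $\kappa^+$. The following fact is standard (see \cite{Tod07}).

\begin{lemma}\label{lemma:walk}
Let $\nu\in E$ and $\nu\leq\alpha<\kappa^+$. There is $\lambda<\nu$ such that, whenever $\lambda<\gamma\leq\nu$, the walk from $\alpha$ to $\gamma$ is the walk from $\alpha$ to $\nu$ followed by the walk from $\nu$ to $\gamma$.
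\end{lemma}

\begin{proof}
Let $\zeta_0>\dots>\zeta_m$ be the walk from $\alpha$ to $\nu$. For $l<m$, the set $C_{\zeta_l}\cap\nu$ is a proper initial segment of $C_{\zeta_l}$. It therefore has cardinality less than $\kappa$ and is bounded in $\nu$. Let $\lambda<\nu$ bound all these sets. If $\lambda<\gamma\leq\nu$, then $\st(\gamma,\zeta_l)=\st(\nu,\zeta_l)$ for all $l<m$.
\end{proof}

In the situation of this lemma, $\nu$ can be recovered from $\gamma$ and $\alpha$ once the number $\rho_2(\gamma,\nu)$ is known. We now show that this number can be fixed in advance when $\gamma$ is a critical point.

\begin{definition}
Let $S\subseteq E$ and $k<\omega$.
\begin{enumerate}
\item $S$ \emph{omits $k$} if there is a function $a:S\to\kappa^+$, with $a(\nu)\geq\nu$ for all $\nu\in S$, such that
$$\rho_2(\crit(\nu,\nu'),\nu)~\neq~k$$
for all $\nu,\nu'\in S$ for which $[\nu,a(\nu)]$ and $[\nu',a(\nu')]$ are synchronized.
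\item $S$ is \emph{$k$-small} if there is a regressive function on $S$ each of whose fibers is a union of at most $\kappa$ many sets that omit $k$.
\end{enumerate}
\end{definition}

Both properties hold for singletons and pass to subsets. Moreover, a union of $\kappa$ many $k$-small sets is $k$-small: make the sets disjoint and take the union of the regressive functions.

\begin{lemma}\label{lemma:k}
There is $k<\omega$ such that $E$ is not $k$-small.
\end{lemma}

\begin{proof}
Suppose that, for every $k<\omega$, some function $f_k$ witnesses that $E$ is $k$-small. Since $\kappa$ is regular and uncountable, the function $\nu\mapsto\sup_kf_k(\nu)$ is regressive on $E$. By Fodor's Lemma, it is constant on a set $S_0$ of cardinality $\kappa^+$. Each $f_k$ takes at most $\kappa$ many values on $S_0$, so $S_0$ is a union of at most $\kappa$ many sets that omit $k$. As $\kappa^\omega=\kappa$, some $S_1\subseteq S_0$ of cardinality $\kappa^+$ omits every $k<\omega$. Let $a_k$ witness that $S_1$ omits $k$, and put $a(\nu)=\sup_ka_k(\nu)$.

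By Lemma \ref{lemma:thinning}, there are $S_2\subseteq S_1$ of cardinality $\kappa^+$ and $\eps<\kappa$ such that, for all $\nu,\nu'\in S_2$, we have $a(\nu)\equiv_\eps a(\nu')$ and the witnessing map sends $a_k(\nu)$ to $a_k(\nu')$ for every $k$. Lemma \ref{lemma:sync} provides $\nu,\nu'\in S_2$ such that $[\nu,a(\nu)]$ and $[\nu',a(\nu')]$ are synchronized. By parts (i) and (ii) of Lemma \ref{lemma:critical}, the intervals $[\nu,a_k(\nu)]$ and $[\nu',a_k(\nu')]$ are synchronized for every $k$. For $k=\rho_2(\crit(\nu,\nu'),\nu)$, this contradicts the choice of $a_k$.
\end{proof}

Fix such a number $k$ for the rest of the paper. Call a set $B\subseteq\kappa^+$ \emph{large} if $B\cap E$ is not $k$-small. Large sets have cardinality $\kappa^+$. If $\zeta_0>\dots>\zeta_m$ is the walk from $\alpha$ to $\gamma$ and $m\geq k$, we write
$$\pt(\gamma,\alpha)~=~\zeta_{m-k}.$$
If $m<k$, then $\pt(\gamma,\alpha)$ is undefined.

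\begin{lemma}\label{lemma:disjoint}
There is a sequence $\seq{(\eps_j,B_j)}{j<\kappa}$ such that each $B_j$ is a large $\eps_j$-type and the sets $B_j$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $Z$ be the union of all types that are not large. There are at most $\kappa$ many types, so $Z$ is not large. Fix $\nu\in E\setminus Z$.

Suppose that $\eps_l$ has been chosen for all $l<j$. Pick $\delta_j\in D_\nu$ above all these ordinals. The $\delta_j$-type of $\nu$ is large, so it has an element $\nu_j\notin Z\cup\{\nu\}$. Pick $\eps_j\in D_{\nu_j}$ with $\eps_j>\Delta(\nu,\nu_j)$, and let $B_j$ be the $\eps_j$-type of $\nu_j$. This type is large because $\nu_j\notin Z$.

Assume that $l<j$ and $\zeta\in B_l\cap B_j$. Then $\nu_l\equiv_{\eps_l}\zeta\equiv_{\eps_j}\nu_j\equiv_{\delta_j}\nu$ and $\eps_l<\delta_j<\eps_j$. Two applications of Lemma \ref{lemma:basic}(ii) give $\nu_l\equiv_{\eps_l}\nu$. This contradicts $\eps_l>\Delta(\nu,\nu_l)$.
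\end{proof}

\begin{proposition}\label{proposition:main}
Let $B$ be large, let $\sigma<\kappa$, and let $\calF$ be a block family over $\kappa^+$ of width $\theta$, where $0<\theta<\kappa$. Then there are distinct $\vec\alpha,\vec\beta\in\calF$ and ordinals $\delta\in[\sigma,\kappa)$, $\gamma,\gamma'<\kappa^+$ and $\nu\in B$ such that the following statements hold for all $i<\theta$.
\begin{enumerate}
\item $\alpha_i$ and $\beta_i$ are similar, and $\Delta(\alpha_i,\beta_i)=\delta$.
\item $\crit(\alpha_i,\beta_i)=\gamma$ and $\pi^\delta_{\alpha_i,\beta_i}(\gamma)=\gamma'$.
\item $\pt(\gamma,\alpha_i)=\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu\in B\cap E$. At most $\kappa$ many members of $\calF$ have an entry below $\nu$, so we can choose $\vec\alpha^\nu\in\calF$ with all entries at least $\nu$. Put $a(\nu)=\sup_{i<\theta}\alpha^\nu_i$. Since $\theta<\kappa=\operatorname{cof}(\nu)$, there is an ordinal $f(\nu)<\nu$ that satisfies the conclusion of Lemma \ref{lemma:walk} for $\nu$ and all $\alpha^\nu_i$ simultaneously.

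The function $f$ is regressive and $B\cap E$ is not $k$-small. So some fiber $f^{-1}\{\lambda\}$ is not a union of at most $\kappa$ many sets that omit $k$. Apply Lemma \ref{lemma:thinning} to this fiber, attaching to $\nu$ the ordinal $a(\nu)$ and the sequence consisting of $\lambda$ and all $\alpha^\nu_i$. One of the resulting sets $S$ does not omit $k$. For this set, there is $\eps\in[\sigma,\kappa)$ such that, for all $\nu,\nu'\in S$, we have $a(\nu)\equiv_\eps a(\nu')$ and the witnessing map fixes $\lambda$ and sends each $\alpha^\nu_i$ to $\alpha^{\nu'}_i$.

Since $S$ does not omit $k$, there are $\nu,\nu'\in S$ such that $[\nu,a(\nu)]$ and $[\nu',a(\nu')]$ are synchronized and $\gamma=\crit(\nu,\nu')$ satisfies $\rho_2(\gamma,\nu)=k$. Set
$$\delta=\Delta(\nu,\nu'),\quad\pi=\pi^\delta_{a(\nu),a(\nu')},\quad\gamma'=\pi(\gamma),\quad\vec\alpha=\vec\alpha^\nu,\quad\vec\beta=\vec\alpha^{\nu'}.$$
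By Lemma \ref{lemma:critical}(ii), we have $\delta\geq\eps\geq\sigma$, $\pi(\lambda)=\lambda$ and $\pi(\alpha_i)=\beta_i$ for all $i<\theta$. Statements (i) and (ii) now follow from Lemmas \ref{lemma:critical}(i) and \ref{lemma:basic}(i). In particular, $\vec\alpha\neq\vec\beta$ because $\delta<\kappa$.

By Lemma \ref{lemma:critical}(iii), we have $f(\nu)=\lambda<\gamma\leq\nu$. So the walk from $\alpha_i$ to $\gamma$ ends with the walk from $\nu$ to $\gamma$, which has exactly $k$ steps. This proves (iii).
\end{proof}

\section{The construction of entangled sets}\label{section:construction}

We now turn each ordinal into an element of ${}^\kappa\mu$ in such a way that the first difference between two of these elements is located at the critical point.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $P$ be the set of ordered pairs of distinct ordinals below $\mu$. An \emph{instruction} is a pair $(\sigma,g)$, where $\sigma<\kappa$ and $g$ is a function from a set of fewer than $\kappa$ many $\sigma$-types into $P$. Since $\mu\leq\kappa=\kappa^{<\kappa}$, we can list all instructions as $\seq{(\sigma_j,g_j)}{j<\kappa}$. Let $\seq{(\eps_j,B_j)}{j<\kappa}$ be given by Lemma \ref{lemma:disjoint}.

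For $\alpha<\kappa^+$, order the set
$$I_\alpha~=~\Set{(\delta,\gamma)}{\delta\in D_\alpha,~\gamma\in M(\alpha,\delta)}$$
lexicographically. It has order type $\kappa$. We assign a \emph{label} $\ell(\alpha,\delta,\gamma)\in P$ to each $(\delta,\gamma)\in I_\alpha$. Suppose that $\pt(\gamma,\alpha)$ is defined and that there are $j<\kappa$ and $K\in\dom(g_j)$ with
$$\pt(\gamma,\alpha)\in B_j,\qquad\max\{\eps_j,\sigma_j\}\leq\delta\qquad\text{and}\qquad\alpha\in K.$$
Then $j$ and $K$ are unique, and we set $\ell(\alpha,\delta,\gamma)=g_j(K)$. In all other cases, we set $\ell(\alpha,\delta,\gamma)=(0,1)$.

\begin{claim}\label{claim:label}
If $\alpha\equiv_\delta\beta$, $\pi=\pi^\delta_{\alpha,\beta}$ and $\gamma\in M(\alpha,\delta)$, then $\ell(\alpha,\delta,\gamma)=\ell(\beta,\delta,\pi(\gamma))$.
\end{claim}

\begin{proof}[Proof of the Claim]
By (b), the walk from $\alpha$ to $\gamma$ stays in $M(\alpha,\delta)$, and $\pi$ maps it onto the walk from $\beta$ to $\pi(\gamma)$. So $\nu=\pt(\gamma,\alpha)$ is defined if and only if $\pt(\pi(\gamma),\beta)$ is defined, and in that case the latter ordinal is $\pi(\nu)$. We have $\nu\equiv_\delta\pi(\nu)$ by Lemma \ref{lemma:basic}(i). By Lemma \ref{lemma:basic}(ii), the ordinals $\nu$ and $\pi(\nu)$ belong to the same $\eps$-types for all $\eps\leq\delta$, and so do $\alpha$ and $\beta$. The two labels are therefore defined by the same clause, with the same $j$ and $K$.
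\end{proof}

Fix an injective numbering, by ordinals below $\kappa$, of all pairs $(\eps,K)$ in which $K$ is an $\eps$-type. Given $\delta\in D_\gamma$, let $\eps$ be the least element of $D_\gamma$ above $\delta$ and let $K$ be the $\eps$-type of $\gamma$. Define $w(\gamma,\delta)<\kappa$ to be the number of $(\eps,K)$.

\begin{claim}\label{claim:number}
If $\gamma\equiv_\delta\gamma'$, then $w(\gamma,\delta)=w(\gamma',\delta)$ if and only if $\Delta(\gamma,\gamma')>\delta$.
\end{claim}

\begin{proof}[Proof of the Claim]
If the two numbers agree, then $\gamma$ and $\gamma'$ have the same $\eps$-type for some $\eps>\delta$. Conversely, suppose that $\gamma\equiv_\sigma\gamma'$ for some $\sigma>\delta$. By Lemma \ref{lemma:basic}(ii), the clubs $D_\gamma$ and $D_{\gamma'}$ have the same least element $\eps\leq\sigma$ above $\delta$, and $\gamma\equiv_\eps\gamma'$.
\end{proof}

If $(\delta,\gamma)\in I_\alpha$, then $\delta\in D_\gamma$ by Lemma \ref{lemma:basic}(i), so $w(\gamma,\delta)$ is defined. With $(p,q)=\ell(\alpha,\delta,\gamma)$, consider the word
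$$u(\alpha,\delta,\gamma)~=~\langle\,\underbrace{q,q,q,\dots}_{\text{length }w(\gamma,\delta)}\,\rangle^\frown\langle p\rangle.$$
Let $x_\alpha$ be the concatenation of these words along $I_\alpha$. The words are nonempty and have length less than $\kappa$, and $\kappa$ is regular. Hence $x_\alpha\in{}^\kappa\mu$.

\begin{claim}\label{claim:split}
Let $\alpha$ and $\beta$ be distinct and similar. Put $\delta=\Delta(\alpha,\beta)$, $\gamma=\crit(\alpha,\beta)$, $\gamma'=\pi^\delta_{\alpha,\beta}(\gamma)$ and $(p,q)=\ell(\alpha,\delta,\gamma)$. Then $w(\gamma,\delta)\neq w(\gamma',\delta)$, $x_\alpha\neq x_\beta$ and
$$\spl(x_\alpha,x_\beta)~=~\begin{cases}(p,q),&\text{if }w(\gamma,\delta)<w(\gamma',\delta),\\(q,p),&\text{if }w(\gamma,\delta)>w(\gamma',\delta).\end{cases}$$
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\pi=\pi^\delta_{\alpha,\beta}$. By Lemma \ref{lemma:basic}(ii), the map $(\eps,\zeta)\mapsto(\eps,\pi(\zeta))$ is an order isomorphism between the initial segments of $I_\alpha$ and $I_\beta$ that consist of the pairs with $\eps\leq\delta$. Claim \ref{claim:label}, applied at each such $\eps$, shows that this map preserves labels.

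Suppose that $(\eps,\zeta)$ precedes $(\delta,\gamma)$ in $I_\alpha$. Then $\zeta\equiv_\eps\pi(\zeta)$ and $\Delta(\zeta,\pi(\zeta))\geq\delta$. If $\eps=\delta$, the last inequality is strict by the minimality of $\gamma$. So $\Delta(\zeta,\pi(\zeta))>\eps$ in every case, and Claim \ref{claim:number} gives $u(\alpha,\eps,\zeta)=u(\beta,\eps,\pi(\zeta))$.

Thus $x_\alpha$ and $x_\beta$ have a common initial segment that is followed by $u(\alpha,\delta,\gamma)$ in $x_\alpha$ and by $u(\beta,\delta,\gamma')$ in $x_\beta$. Both words have the label $(p,q)$. Since $\Delta(\gamma,\gamma')=\delta$, Claim \ref{claim:number} shows that $w(\gamma,\delta)\neq w(\gamma',\delta)$. The first difference occurs at the last position of the shorter word. There, the shorter word has the value $p$ and the longer word has the value $q$.
\end{proof}

Define
$$X~=~\Set{x_\alpha}{\alpha\in B_0}.$$
Any two elements of $B_0$ are similar, so the map $\alpha\mapsto x_\alpha$ is injective on $B_0$ by Claim \ref{claim:split}. Hence $X$ has cardinality $\kappa^+$.

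To show that $X$ is fully entangled, fix $0<\theta<\kappa$, a block family of width $\theta$ over $X$, and pairs $(p_i,q_i)\in P$ for $i<\theta$. Let $\calF$ be the corresponding block family over $B_0$. For each $\vec\alpha\in\calF$, there is $\sigma\in\bigcap_{i<\theta}D_{\alpha_i}$ above $\Delta(\alpha_i,\alpha_{i'})$ for all $i\neq i'$. The $\sigma$-types $K_i$ of the ordinals $\alpha_i$ are then pairwise distinct. There are at most $\kappa$ many possibilities for $\sigma$ and $\seq{K_i}{i<\theta}$. After shrinking $\calF$, we may assume that these objects are the same for all $\vec\alpha\in\calF$.

Choose $j<\kappa$ such that $\sigma_j=\sigma$ and $g_j(K_i)=(p_i,q_i)$ for all $i<\theta$. Apply Proposition \ref{proposition:main} to $B_j$, $\max\{\eps_j,\sigma_j\}$ and $\calF$, and let $\vec\alpha$, $\vec\beta$, $\delta$, $\gamma$ and $\gamma'$ be the resulting objects. For every $i<\theta$, we have $\pt(\gamma,\alpha_i)\in B_j$, $\max\{\eps_j,\sigma_j\}\leq\delta$ and $\alpha_i\in K_i$. Hence
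$$\ell(\alpha_i,\delta,\gamma)~=~(p_i,q_i).$$
Now apply Claim \ref{claim:split} to each pair $\alpha_i,\beta_i$, noting that $\delta$, $\gamma$ and $\gamma'$ do not depend on $i$. If $w(\gamma,\delta)<w(\gamma',\delta)$, then $\spl(x_{\alpha_i},x_{\beta_i})=(p_i,q_i)$ for all $i<\theta$. Otherwise, $\spl(x_{\beta_i},x_{\alpha_i})=(p_i,q_i)$ for all $i<\theta$. In both cases, two members of the given family realize the prescribed pairs.
\end{proof}

\section{Injective images of closed sets}\label{section:closed}

In this section, we estimate the complexity of the set constructed above. We use the following result of L\"ucke and Schlicht.

\begin{theorem}[{\cite[Theorem 1.12]{LS15}}]\label{theorem:LS}
If $\varphi$ is a $\Sigma_1$-formula and $y\in{}^\kappa\kappa$, then $\Set{x\in{}^\kappa\kappa}{\LL[x,y]\models\varphi(x,y)}$ is a continuous injective image of a closed subset of ${}^\kappa\kappa$.
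\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:closed}]
(i) By assumption, $\kappa^+$ is the successor in $\LL$ of some cardinal $\lambda$ of $\LL$. Let $z\subseteq\kappa$ code a well-order of type $\lambda$. Then $(\kappa^+)^{\LL[z]}=\kappa^+$. For each $\alpha<\kappa^+$, let $e_\alpha$ and $C_\alpha$ be the $<_{\LL[z]}$-least objects with the properties listed at the beginning of Section \ref{section:types}. With these choices and $\mu=\kappa$, carry out the construction of Sections \ref{section:types}--\ref{section:construction} in $\VV$. The resulting set $X$ is fully entangled in $\VV$.

As there are at most $\kappa$ many types, there is $\eta<\kappa^+$ such that every type meets $\eta+1$. An $\eps$-type can then be named by a pair $(\eps,i)\in\kappa\times\kappa$ such that $e_\eta(i)$ belongs to it. Using these names, we find $y\in{}^\kappa\kappa$ that codes $z$, $\eta$, $k$, the sequences $\seq{(\eps_j,B_j)}{j<\kappa}$ and $\seq{(\sigma_j,g_j)}{j<\kappa}$, and the numbering used to define $w$.

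For $\alpha<\kappa^+$, the function $x_\alpha$ and the truth value of the statement $\alpha\in B_0$ are computed from $y$ and the sequence
$$\seq{(e_\gamma,C_\gamma)}{\gamma\leq\max\{\alpha,\eta\}}.$$
This computation is absolute for transitive models of $\ZFC^-$ that contain these objects. Let $\varphi(x,y)$ be the $\Sigma_1$-formula which says that there are a transitive model $N$ of $\ZFC^-$ with $y\in N$ and an ordinal $\alpha\in N$ such that
\begin{itemize}
\item $\LL[z]^N$ contains objects with the properties required of $e_\gamma$ and $C_\gamma$ for all $\gamma\leq\max\{\alpha,\eta\}$, and
\item computing with the least such objects, $N$ finds that $\alpha\in B_0$ and $x=x_\alpha$.
\end{itemize}
The canonical well-order of $\LL[z]^N$ is an initial segment of $<_{\LL[z]}$, so every such $N$ computes correctly. Conversely, every $\alpha\in B_0$ lies in a suitable level of $\LL[y]$. Hence $X=\Set{x\in{}^\kappa\kappa}{\LL[x,y]\models\varphi(x,y)}$, and Theorem \ref{theorem:LS} applies.

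(ii) By (i), there are a closed set $Y\subseteq{}^\kappa\kappa$ and a continuous bijection $f:Y\to X$. Let $c$ be the coloring of $[X]^2$ from the proof of Corollary \ref{corollary:coloring}. Then $d(x,x')=c(f(x),f(x'))$ is a continuous coloring of $[Y]^2$ that takes every value on the pairs from any subset of $Y$ of cardinality $\kappa^+$.

(iii) Let $T$ be the tree of all proper initial segments of elements of $Y$. Join two points of ${}^\kappa\kappa$ by an edge if they have incomparable initial segments $s,t\in T$ such that $d(x,x')=0$ for all $x\in N_s\cap Y$ and $x'\in N_t\cap Y$. This defines an open graph on ${}^\kappa\kappa$. Since $d$ is continuous, its restriction to $Y$ is $d^{-1}\{0\}$. In particular, $Y$ contains neither a clique nor an independent set of cardinality $\kappa^+$. Therefore ${}^\kappa\kappa$ is not a union of $\kappa$ many independent sets.

If $r\in{}^{<\kappa}\kappa\setminus T$, then $N_r$ is independent, because incomparable initial segments of two points of $N_r$ extend $r$ and so lie outside $T$. Since $Y$ is closed, these sets cover the complement of $Y$. A clique therefore has at most $\kappa$ many points outside $Y$, and hence has cardinality at most $\kappa$.
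\end{proof}

\section{Questions}

Our construction depends on the fact that every ordinal below $\kappa^+$ can be enumerated in length $\kappa$. It gives no information about larger sets.

\begin{question}
Assume that $2^\kappa>\kappa^{++}$. Must ${}^\kappa2$ have a subset of cardinality $\kappa^{++}$ that is entangled with respect to families of $\kappa^{++}$ many disjoint finite tuples?
\end{question}

Corollary \ref{corollary:coloring} concerns one carefully built set. We do not know how widespread its behavior is.

\begin{question}
Does every subset of ${}^\kappa\kappa$ of cardinality $\kappa^+$ carry a continuous coloring with two colors that has no homogeneous set of cardinality $\kappa^+$?
\end{question}

Finally, Theorem \ref{theorem:closed} shows that $\OGA_\kappa({}^\kappa\kappa)$ needs an inaccessible cardinal, as the perfect set property for closed sets is known to do, although it does not mention perfect sets.

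\begin{question}
Does $\OGA_\kappa({}^\kappa\kappa)$ imply that every closed subset of ${}^\kappa\kappa$ of cardinality greater than $\kappa$ contains a continuous injective image of ${}^\kappa2$?
\end{question}

\end{document}
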